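\documentclass[11pt,oneside,notitlepage]{amsart}
\usepackage{mathpazo,amssymb}

\let\Person\textsc
\newcommand{\Sect}[1]{\bigbreak\centerline{\S.~#1.}\nobreak\bigskip}
\newcommand{\rs}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf There are infinitely many characters of every given order\\
whose $L$-series do not vanish at the centre.}\\[5pt]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

MSC-Class: 11M20; 11M06; 11R42; 11L40

\bigskip

The series $L(s,\chi)$, which \Person{Dirichlet}~\cite{D} showed to be
different from zero at $s=1$, are expected to be different from zero at the
centre $s=\frac12$ of their functional equation as well. For real characters
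this is a conjecture of \Person{Chowla}~\cite{C}. What is known comes from
mean values. Among the primitive characters of a large modulus, a proportion
of at least $\frac13-o(1)$ has the property, by \Person{Iwaniec} and
\Person{Sarnak}~\cite{IS}, and \Person{Durkan} and
\Person{Pearce-Crump}~\cite{DP} have recently raised this to $\frac38-o(1)$.
Such results say nothing about the characters of a given order, that is,
about cyclic fields of a given degree. Of the roughly $Q^2$ characters with
conductor up to $Q$, only $Q^{1+o(1)}$ have that order. For these thin
families the first thing to decide is the statement: ``for every integer
$r\geq2$ there are infinitely many primitive characters $\chi$ of order
exactly $r$ with $L(\frac12,\chi)\neq0$.''

For $r=2$ this was proved by \Person{Jutila}~\cite{J2}, and with a positive
proportion by \Person{Soundararajan}~\cite{S}. For $r=3$ it was proved by
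\Person{Baier} and \Person{Young}~\cite{BY}, who found $Q^{6/7-\eps}$ such
characters with conductor up to $Q$. \Person{Gao} and \Person{Zhao}~\cite{GZ}
treated $r=4$ under the \Person{Lindel\"of} hypothesis. Arbitrary orders were
reached by \Person{Friedberg}, \Person{Hoffstein} and
\Person{Lieman}~\cite{FHL} and by \Person{Blomer}, \Person{Goldmakher} and
\Person{Louvel}~\cite{BGL}, but over a ground field that contains the $r$-th
roots of unity. Over the rational numbers we know of no proof for general
$r$, nor for a single prime $r\geq5$. The obstacle is that the sum of
$\chi(n)$ over the family is a character sum in the $r$-th cyclotomic field,
with a modulus whose norm is about $n^{\varphi(r)}$. For the values of $n$
that occur, such sums are far too short for the known estimates.

We shall prove the statement without estimating these sums, by the principle
of \S.~5 of \Person{Dirichlet}'s memoir. There a summation over all
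characters produces a series without negative terms, and the vanishing of an
$L$-series is refuted by a comparison with the contribution of the principal
character. The characters of order $r$ and bounded conductor do not form a
group, but the same positivity holds if we sum over all \emph{quotients} of
two characters from a given set. The principal character then turns out to
be just too large. A small cancellation among the signs of the functional
equations, which the reciprocity law provides, is enough to overcome this.
The argument works over any number field and gives the following result.

\medskip

\emph{Let $F$ be a number field that does not contain a primitive $r$-th root
of unity, for example $F=\mathbb{Q}$ and $r\geq3$, and let $\eps>0$. For all
sufficiently large $Q$ there are at least $Q^{7/8-\eps}$ primitive ray class
characters $\chi$ of $F$, of order exactly $r$ and with conductor of norm at
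most $Q$, for which $L(\frac12,\chi)\neq0$.}

\medskip

No hypothesis is assumed. We do not obtain a positive proportion. Several of
the tools are borrowed: sums over quotients of characters are familiar from
the method of \Person{Hal\'asz} and \Person{Montgomery}~\cite{M}; the estimate
of \S.~4 is of the kind introduced by \Person{Heilbronn}~\cite{H} and used for
residue symbols in~\cite{FIMR}; and \S.~6 adapts an argument of
\Person{Jutila}~\cite{J1} and \Person{Heath-Brown}~\cite{HB}. We carry out the
proof first for $F=\mathbb{Q}$, where every step can be seen with ordinary
characters, and pass to other fields afterwards. Implied constants may depend
on $F$, $r$ and $\eps$.

\Sect{1}

Let $r\geq3$, let $K$ be the field of $r$-th roots of unity, $\cO$ its ring of
integers and $d$ its degree. For a prime ideal $\fq$ not dividing $r$ and for
$\beta\in\cO$, the symbol $\bigl(\frac{\beta}{\fq}\bigr)$ is zero if $\fq$
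divides $\beta$. Otherwise it is the $r$-th root of unity congruent to
$\beta^{(\Nm\fq-1)/r}$ modulo $\fq$. It is extended multiplicatively in the
lower entry.

We call a number of $\cO$ primary if it is $\equiv1$ (mod.~$r^3$). By the
binomial series, a primary number is an $r$-th power in the completion of $K$
at every prime dividing $r$, and $K$ has no real place. If therefore $\varpi$
is a primary prime element, and if we put $\bigl(\frac{\varpi}{\fq}\bigr)=1$
for the primes $\fq$ dividing $r$, the general reciprocity law
\cite[Chap.~VI, \S8]{N} takes the form
\begin{equation}\label{rec}
\rs{\varpi}{\beta}=\rs{\beta}{\varpi}
\end{equation}
for every $\beta\in\cO$ not divisible by $\varpi$.

Let $X$ be large. By the prime ideal theorem for ray classes~\cite{L}, there
are $\gg X/\log X$ rational primes $p$ with $\frac12X<p\leq X$ that are norms
of primary prime elements. For each of them we choose one such element
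$\varpi$. The primary units have finite index in the group of all units, so
after multiplying $\varpi$ by one of them we may suppose that all its
conjugates are $\ll X^{1/d}$. We call the set of the chosen elements $\cP$,
and have
\begin{equation}\label{size}
X/\log X\ll|\cP|\leq X.
\end{equation}
The norms of $\varpi,\varpi'\in\cP$ will always be written $p,p'$. They are
different when $\varpi\neq\varpi'$.

The residue field of $\varpi$ has $p$ elements. Hence
\[ \chi_\varpi(n)=\rs{n}{\varpi} \]
is a character modulo $p$ of order exactly $r$, and \eqref{rec} with
$\beta=-1$ shows that it is even. The characters we shall study are the
quotients
\[ \chi_\varpi\overline{\chi}_{\varpi'},\qquad \varpi\neq\varpi'. \]
Each is even, primitive, of order exactly $r$ and of conductor
$pp'\leq X^2$. Because $r\geq3$, different ordered pairs give different
characters.

\Sect{2}

Put $G(s)=\pi^{-s/2}\Gamma(s/2)$. For an even primitive character $\chi$ of
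conductor $q>1$, the function $q^{s/2}G(s)L(s,\chi)$ is entire, and
\begin{equation}\label{fe}
G(\tfrac12-s)L(\tfrac12-s,\chi)
 =W(\chi)\,q^{s}\,G(\tfrac12+s)L(\tfrac12+s,\overline{\chi}).
\end{equation}
Here $W(\chi)$ is the \Person{Gauss} sum divided by $\sqrt q$, and has
modulus~$1$. The multiplication rule for \Person{Gauss} sums gives, for our
quotients,
\begin{equation}\label{sign}
W(\chi_\varpi\overline{\chi}_{\varpi'})
 =W(\chi_\varpi)\,W(\overline{\chi}_{\varpi'})\,
  \chi_\varpi(p')\,\overline{\chi}_{\varpi'}(p).
\end{equation}

For $y>0$ and any $c>0$ let
\begin{equation}\label{V}
V(y)=\frac1{2\pi i}\int_{(c)}\frac{G(\frac12+s)}{G(\frac12)}\,
      y^{-s}\,\frac{ds}{s},
\end{equation}
the integral being taken along the line of real part $c$. By
\Person{Euler}'s integral we have
$G(\frac12+s)/G(\frac12)=\int_0^\infty t^s\,d\nu(t)$ with a probability
density $d\nu$, and therefore $V(y)=\int_y^\infty d\nu$. Thus $V$ lies
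between $0$ and $1$, tends to $1$ as $y\to0$, and decreases faster than any
power of $y$ as $y\to\infty$.

Now let $Y>0$, and consider
\[ \frac1{2\pi i}\int_{(1)}L(\tfrac12+s,\chi)\,
   \frac{G(\frac12+s)}{G(\frac12)}\,Y^s\,\frac{ds}{s}. \]
Moving the line to real part $-1$ and applying \eqref{fe}, we obtain the
well-known formula
\begin{equation}\label{afe}
L(\tfrac12,\chi)=\sum_n\frac{\chi(n)}{\sqrt n}V\Bigl(\frac nY\Bigr)
 +W(\chi)\sum_n\frac{\overline{\chi}(n)}{\sqrt n}V\Bigl(\frac{nY}{q}\Bigr).
\end{equation}
We are free to take the same $Y$ for all characters, whatever their
conductors.

\Sect{3}

Let $\cQ$ be any subset of $\cP$ and $R$ the number of its elements. We add
the equations \eqref{afe} for all quotients formed from two different
elements of $\cQ$, and write the result as
\[ \sum_{\varpi\neq\varpi'}L(\tfrac12,\chi_\varpi\overline{\chi}_{\varpi'})
   =A+B, \]
where $A$ comes from the first series and $B$ from the second.

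If we admit in $A$ also the $R$ pairs with $\varpi=\varpi'$, the sum over the
pairs becomes the square of a modulus. Each added pair belongs to a principal
character and contributes at most $\sum n^{-1/2}V(n/Y)\ll\sqrt Y$. Therefore
\begin{equation}\label{A}
A=\sum_n\frac{V(n/Y)}{\sqrt n}\,
   \Bigl|\sum_{\varpi\in\cQ}\chi_\varpi(n)\Bigr|^2+O\bigl(R\sqrt Y\bigr).
\end{equation}
No term of this series is negative, and the first is $R^2V(1/Y)$.

For the first term to outweigh the principal characters, $Y$ must be small
compared with $R^2$, and hence small compared with the conductors. Then
$B$ is not negligible term by term, and we have to find some cancellation in
it. Any fixed power of $X$ will suffice.

\Sect{4}

The only factor of \eqref{sign} that does not split into a function of
$\varpi$ and a function of $\varpi'$ is
$\chi_\varpi(p')\overline{\chi}_{\varpi'}(p)$. To study it we put, for
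$\beta\in\cO$,
\[ \psi_\varpi(\beta)=\rs{\Nm\beta}{\varpi}\,\overline{\rs{\beta}{p}}. \]
This is a character of the group of units of $\cO/p\cO$, extended by zero.
By \eqref{rec} we have
\begin{equation}\label{kernel}
\chi_\varpi(p')\,\overline{\chi}_{\varpi'}(p)=\psi_\varpi(\varpi'),
\end{equation}
and both sides vanish for $\varpi=\varpi'$.

The character $\psi_\varpi$ is not principal. Indeed $p$ splits completely in
$K$. Let $g$ be a primitive root of $p$, and choose $\beta$ congruent to $g$
modulo the complex conjugate $\overline{\varpi}$ and congruent to $1$ modulo
the other primes above $p$. Then $\Nm\beta\equiv g$ (mod.~$p$), while
$\bigl(\frac{\beta}{p}\bigr)=\bigl(\frac{g}{\overline{\varpi}}\bigr)
=\overline{\chi}_\varpi(g)$. Hence $\psi_\varpi(\beta)=\chi_\varpi(g)^2$,
which differs from $1$ because $r\geq3$.

Let numbers $b_{\varpi'}$ of modulus at most $1$ be given, and put
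\[ T_\varpi=\sum_{\varpi'\in\cP}b_{\varpi'}\psi_\varpi(\varpi'),
   \qquad k=3d. \]
A product of $k$ elements of $\cP$ has conjugates $\ll X^3$. Its coordinates
in a fixed integral basis of $\cO$ therefore lie in a cube $\mathcal{C}$ of
side $H\asymp X^3$, and no number is such a product in more than $k!$ ways.
Consequently
\[ T_\varpi^{\,k}=\sum_{\beta\in\mathcal{C}}c_\beta\,\psi_\varpi(\beta),
   \qquad \sum_\beta|c_\beta|^2\leq k!\,X^k, \]
with coefficients $c_\beta$ that do not depend on $\varpi$.

Consider the Hermitian matrix with the entries
\[ \sum_{\beta\in\mathcal{C}}\psi_\varpi(\beta)\,
   \overline{\psi}_{\varpi'}(\beta). \]
Its diagonal entries are $\ll H^d$. For $\varpi\neq\varpi'$ the primes $p,p'$
are different, so the summand has sum zero over a complete system of residues
of $\cO$ modulo $pp'$, that is, over every cube of side $pp'$. Such cubes fill
$\mathcal{C}$ up to $\ll H^{d-1}X^2$ points. The moduli of the entries in any
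row thus have a sum
\[ \ll H^d+X\cdot H^{d-1}X^2\ll X^{k}, \]
and this bounds the largest eigenvalue. That eigenvalue is the square of the
operator norm of the matrix $(\psi_\varpi(\beta))$, so that
\[ \sum_{\varpi\in\cP}|T_\varpi|^{2k}\ll X^k\sum_\beta|c_\beta|^2\ll X^{2k}. \]
By \Person{H\"older}'s inequality, $\sum|T_\varpi|\ll X^{2-1/(2k)}$. If we put
$\eta=\frac1{6d}$, we have therefore
\begin{equation}\label{bil}
\sum_{\varpi,\varpi'\in\cP}a_\varpi b_{\varpi'}\psi_\varpi(\varpi')
 \ll X^{2-\eta}
\end{equation}
for all coefficients $a_\varpi,b_{\varpi'}$ of modulus at most $1$.

\Sect{5}

We return to $B$. We insert \eqref{sign}, \eqref{kernel} and the integral
\eqref{V} with $c=1$, and find
\[ B=\frac1{2\pi i}\int_{(1)}\frac{G(\frac12+s)}{G(\frac12)}
   \Bigl(\frac{X^2}{Y}\Bigr)^{s}\sum_n\frac1{n^{1/2+s}}
   \sum_{\varpi,\varpi'\in\cQ}a_\varpi b_{\varpi'}\psi_\varpi(\varpi')
   \,\frac{ds}{s}, \]
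where
\[ a_\varpi=W(\chi_\varpi)\,\overline{\chi}_\varpi(n)\Bigl(\frac pX\Bigr)^s,
   \qquad
   b_{\varpi'}=W(\overline{\chi}_{\varpi'})\,\chi_{\varpi'}(n)
   \Bigl(\frac{p'}X\Bigr)^s. \]
These coefficients have modulus at most $1$, and we extend them by zero
outside $\cQ$. The sum over $n$ and the integral converge absolutely, so
\eqref{bil} gives $B\ll X^{4-\eta}/Y$.

We now choose $Y=X^{2-\eta/2}$ and suppose $R\geq X^{1-\eta/5}$. Then
\[ \frac{B}{R^2}\ll X^{-\eta/10},\qquad
   \frac{R\sqrt Y}{R^2}\leq X^{-\eta/20}, \]
and with \eqref{A} we arrive at the equation
\begin{equation}\label{main}
\frac1{R^2}\sum_{\substack{\varpi,\varpi'\in\cQ\\ \varpi\neq\varpi'}}
 L(\tfrac12,\chi_\varpi\overline{\chi}_{\varpi'})
 =\sum_n\frac{V(n/Y)}{\sqrt n}\,
  \Bigl|\frac1R\sum_{\varpi\in\cQ}\chi_\varpi(n)\Bigr|^2
  +O\bigl(X^{-\eta/20}\bigr).
\end{equation}
By \eqref{size} we may take $\cQ=\cP$. Keeping on the right only the term
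$n=1$, we obtain for large $X$
\begin{equation}\label{first}
\sum_{\varpi\neq\varpi'}L(\tfrac12,\chi_\varpi\overline{\chi}_{\varpi'})
 \geq\tfrac12|\cP|^2.
\end{equation}
The sum is real, since interchanging $\varpi$ and $\varpi'$ conjugates its
terms. At least one term is different from zero, and it belongs to a character
of order $r$ whose conductor lies between $\frac14X^2$ and $X^2$. As $X$ is
arbitrarily large, there are infinitely many such characters, q.~e.~d.

The freedom to choose $\cQ$ shows also that the central values become very
large. Let $z=c\log X\log\log X$ with a small constant $c>0$. The characters
$\chi_\varpi$ take at most $r^{2c\log X}\leq X^{\eta/10}$ different systems of
values at the primes $\ell\leq z$. Hence there is a set $\cQ$ with
$R\geq X^{1-\eta/5}$ on which these values are constant. For every squarefree
$n$ composed of such primes, the inner mean in \eqref{main} then has
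modulus~$1$. If we give these $n$ the weights $n^{-1/2}$, the mean value of
$\log n$ is $\sum_{\ell\leq z}\log\ell/(\sqrt\ell+1)\ll\sqrt z=o(\log X)$. So
at least half of the weight falls on $n\leq X$, where $V(n/Y)\geq\frac12$. The
series in \eqref{main} is thus at least
$\frac14\prod_{\ell\leq z}(1+\ell^{-1/2})$, and one of our characters
satisfies
\[ \operatorname{Re}L(\tfrac12,\chi)\geq
   \exp\Bigl(c'\sqrt{\log X/\log\log X}\Bigr) \]
with a constant $c'>0$.

\Sect{6}

To count the terms of \eqref{first} that do not vanish, we need an upper bound
for the sum of the squares of their moduli. The same positivity supplies it.
For a finite sequence $a=(a_n)$ put
\[ [a]=\sum_{\varpi,\varpi'\in\cP}
   \Bigl|\sum_n a_n\,\chi_\varpi(n)\overline{\chi}_{\varpi'}(n)\Bigr|^2
   =\sum_{m,n}a_m\overline{a}_n
   \Bigl|\sum_{\varpi\in\cP}\chi_\varpi(m)\overline{\chi}_\varpi(n)\Bigr|^2, \]
the pairs $\varpi=\varpi'$ being included. The second expression shows that
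\begin{equation}\label{maj}
[a]\leq[b]\qquad\text{whenever }|a_n|\leq b_n\text{ for all }n.
\end{equation}
For $N\geq1$ let $S(N)$ be the value of $[a]$ when $a_n=n^{-1/2}$ for
$n\leq N$ and $a_n=0$ otherwise. We have $|\cP|^2\leq S(N)\ll X^2N$. Fix a
small $\eps>0$. We shall prove two further inequalities.

The square of $\sum_{n\leq N}\chi(n)n^{-1/2}$ is a sum over $n\leq N^2$ whose
coefficients are at most $\tau(n)n^{-1/2}$, where $\tau$ counts divisors.
\Person{Cauchy}'s inequality and \eqref{maj} therefore give
\begin{equation}\label{square}
S(N)^2\ll X^{2+\eps}S(N^2)\qquad(1\leq N\leq X).
\end{equation}

The second inequality is
\begin{equation}\label{reflect}
S(N)\ll X^{\eps}\bigl(XN+S(X^{2+\eps}/N)\bigr)\qquad(1\leq N\leq X^2).
\end{equation}
To prove it, fix a constant $C$ such that $\sum_{J\leq j<CJ}1/j\geq1$ for all
$J\geq1$, and a smooth function $w\geq0$ with compact support in $(0,\infty)$
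which equals $1$ on $[1,2C]$. We divide the range $n\leq N$ into $O(\log X)$
parts, each contained in an interval $N'\leq n<2N'$ with $N'\leq N$. The sum
over such a part we multiply by
\[ \sum_{J\leq j<CJ}\pm\frac{\chi(j)}{\sqrt j},\qquad
   J=\frac{N}{N'},\quad\chi=\chi_\varpi\overline{\chi}_{\varpi'}. \]
Averaged over all choices of the signs, the squared modulus of this factor is
$\sum|\chi(j)|^2/j\geq\frac12$, because the multiples of $p$ and $p'$
contribute only $O(1/X)$. For each choice of signs, the product is a sum over
$N\leq n<2CN$ whose coefficients do not depend on $\chi$ and have modulus at
most $\tau(n)n^{-1/2}$. By \eqref{maj} it follows that
\[ S(N)\ll X^{\eps}\sum_{\varpi,\varpi'}
   \Bigl|\sum_n\frac{\chi(n)}{\sqrt n}\,w\Bigl(\frac nN\Bigr)\Bigr|^2. \]

The pairs $\varpi=\varpi'$ contribute $\ll XN$ to the last sum. For the others
we use the \Person{Mellin} transform $\widetilde w$ of $w$, which is entire and
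decreases rapidly on vertical lines. The functional equation \eqref{fe} gives
\[ \sum_n\frac{\chi(n)}{\sqrt n}\,w\Bigl(\frac nN\Bigr)
  =W(\chi)\sum_n\frac{\overline{\chi}(n)}{\sqrt n}\cdot
   \frac1{2\pi i}\int_{(c)}\widetilde w(-s)\,
   \frac{G(\frac12+s)}{G(\frac12-s)}\Bigl(\frac{pp'}{nN}\Bigr)^s ds, \]
where in each term $c\geq0$ may be chosen at will. Put $M=X^{2+\eps}/N$. If we
take $c$ large, the terms with $n>M$ are seen to have the sum $O(1)$. In the
remaining terms we take $c=0$, where the quotient of the two values of $G$ has
modulus~$1$. The left side is therefore
\[ \ll1+\int_{-\infty}^{\infty}|\widetilde w(-it)|\,
   \Bigl|\sum_{n\leq M}\frac{\overline{\chi}(n)}{n^{1/2+it}}\Bigr|\,dt. \]
We square, sum over the pairs, and apply \Person{Cauchy}'s inequality and
\eqref{maj}. The result is $\ll S(M)$, which proves \eqref{reflect}.

We now apply in turn \eqref{reflect} together with $S(N)\ll X^2N$, then
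\eqref{square}, and then \eqref{reflect} again. This gives
\[ S(X^{3/2+2\eps})\ll X^{5/2+3\eps},\qquad
   S(X^{3/4+\eps})\ll X^{9/4+2\eps},\qquad
   S(X^{5/4})\ll X^{9/4+3\eps}. \]
Finally we take $Y=X$ in \eqref{afe}. Both series may be cut off at
$n=X^{5/4}$ with an error $O(1)$. In what remains we express $V$ by \eqref{V}
with $c=\eps$, and take the factors $X^s$ and $(pp'/X)^s$, of modulus at most
$X^\eps$, outside the sums over $n$. By \Person{Cauchy}'s inequality and
\eqref{maj},
\begin{equation}\label{second}
\sum_{\varpi\neq\varpi'}
 \bigl|L(\tfrac12,\chi_\varpi\overline{\chi}_{\varpi'})\bigr|^2
 \ll X^{2\eps}S(X^{5/4})\ll X^{9/4+5\eps}.
\end{equation}

If $Z$ of these values are different from zero, then \eqref{first},
\eqref{second} and \Person{Cauchy}'s inequality give
$|\cP|^4\ll ZX^{9/4+5\eps}$. By \eqref{size} we have $Z\geq X^{7/4-6\eps}$ for
large $X$. Putting $Q=X^2$, and remembering that $\eps$ is arbitrary, we obtain
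the number of characters announced in the introduction for $F=\mathbb{Q}$.

\Sect{7}

Now let $F$ be any number field without a primitive $r$-th root of unity, so
that $r\geq3$. From here on $K$ denotes the field obtained by adjoining the
$r$-th roots of unity to $F$, $\cO$ its ring of integers, $d$ its degree over
$\mathbb{Q}$, and $\Nm_{K/F}$ the relative norm. The extension $K/F$ is normal
and not trivial, and $K$ has no real place. Equation \eqref{rec}, the
construction of $\cP$ and the bounds \eqref{size} remain as in \S.~1, with $p$
the absolute norm of $\varpi$. We collect the other facts that are needed.

I. For large $X$ the prime $p$ is unramified in $K$. The number
$\Nm_{K/F}\varpi$ then generates a prime ideal $\fp$ of $F$ of norm $p$, which
splits completely in $K$ into the conjugates of $\varpi$ over $F$. For an
ideal $\mathfrak{a}$ of $F$ prime to $\fp$ we put
\[ \chi_\varpi(\mathfrak{a})=\rs{\varpi}{\mathfrak{a}\cO}. \]
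By \eqref{rec}, the value of $\chi_\varpi$ on a principal integral ideal
$(\alpha)$ is $\bigl(\frac{\alpha}{\varpi}\bigr)$. This depends only on the
residue of $\alpha$ modulo $\fp$, and not on the signs of its conjugates, and
it runs through all $r$-th roots of unity. Thus $\chi_\varpi$ is a ray class
character of order exactly $r$ and conductor $\fp$, unramified at the infinite
places. The quotients $\chi_\varpi\overline{\chi}_{\varpi'}$ with
$\varpi\neq\varpi'$ are again distinct and of order exactly $r$, and their
conductors $\fp\fp'$ have norm at most $X^2$.

II. Let $D$ be the discriminant of $F$, let $r_1$ and $r_2$ be the numbers of
its real and complex places, and put
\[ G(s)=|D|^{s/2}\bigl(\pi^{-s/2}\Gamma(s/2)\bigr)^{r_1}
        \bigl((2\pi)^{-s}\Gamma(s)\bigr)^{r_2}. \]
Let $\chi$ be a primitive ray class character which is not principal and is
unramified at the infinite places, and let $q$ be the norm of its conductor.
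By \Person{Hecke}'s theorem \cite[Chap.~VII, \S8]{N}, the function
$q^{s/2}G(s)L(s,\chi)$ is entire and satisfies \eqref{fe} with $|W(\chi)|=1$.
For two such characters with coprime conductors $\mathfrak{f},\mathfrak{f}'$,
the multiplication rule for \Person{Gauss} sums reads
\[ W(\chi\chi')=W(\chi)\,W(\chi')\,\chi(\mathfrak{f}')\,\chi'(\mathfrak{f}). \]
Hence \eqref{sign} holds with $\fp,\fp'$ in place of $p,p'$. The function
$G(\frac12+s)/G(\frac12)$ is a product of factors of the kind considered in
\S.~2. It belongs in the same way to a probability density $d\nu$, namely the
multiplicative convolution of theirs. So $V$ keeps all its properties, and in
particular is never negative.

III. The number of integral ideals of $F$ with norm at most $x$ is asymptotic
to a positive multiple of $x$, and an ideal of norm $n$ has $\ll n^\eps$
divisors. It follows that $\sum(\Nm\mathfrak{a})^{-3/2}$ converges, and that
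$\sum_{\Nm\mathfrak{a}\leq x}(\Nm\mathfrak{a})^{-1/2}\ll\sqrt x$. It follows
also that, for a suitable constant $C$, the sum of $1/\Nm\mathfrak{a}$ over
$J\leq\Nm\mathfrak{a}<CJ$ is at least $1$ for $J\geq1$ and is bounded for all
$J>0$.

\Sect{8}

We let the sums over $n$ in the preceding sections run over the integral
ideals of $F$, and write the norm wherever the size of $n$ occurred. By II and
III, the equations \eqref{afe} and \eqref{A} are unchanged. The one step that
needs a new verification is the beginning of \S.~4. We now put
\[ \psi_\varpi(\beta)=\rs{\Nm_{K/F}\beta}{\varpi}\,
   \overline{\rs{\beta}{\fp\cO}}\qquad(\beta\in\cO). \]
This is a character modulo $\fp\cO$, and therefore has the period $p$. By I,
its value at $\varpi'$ is $\chi_\varpi(\fp')\overline{\chi}_{\varpi'}(\fp)$,
which is the required form of \eqref{kernel}.

To see that it is not principal, take an automorphism $\sigma$ of $K$ over $F$
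other than the identity, and an integer $g$ of $F$ that is a primitive root
modulo $\fp$. Then $\zeta=\bigl(\frac{g}{\varpi}\bigr)$ is a primitive $r$-th
root of unity. Choose $\beta$ congruent to $g$ modulo $\sigma\varpi$ and
congruent to $1$ modulo the other primes above $\fp$. We have
\[ \Nm_{K/F}\beta\equiv g\ \text{(mod.~$\fp$)},\qquad
   \rs{\beta}{\fp\cO}=\rs{g}{\sigma\varpi}=\sigma\zeta, \]
and so $\psi_\varpi(\beta)=\zeta/\sigma\zeta$. This differs from $1$, since
$\zeta$ generates $K$ over $F$. It is only here that we need $K$ to be larger
than $F$. In the opposite case $\psi_\varpi$ is principal, and for that case we
refer to the investigations \cite{FHL} and \cite{BGL} mentioned at the
beginning.

The rest of \S.~4 used about $\psi_\varpi$ only that it is completely
multiplicative, bounded by $1$ and of period $p$, and that its sum over a
period is zero. Thus \eqref{bil} holds with $\eta=\frac1{6d}$, and the
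computation of \S.~5 yields \eqref{main} and \eqref{first}. The argument of
\S.~6 used only \eqref{maj}, the functional equation and the facts listed
under III, so it yields \eqref{second}. From \eqref{first} and \eqref{second}
we conclude as before that, for large $Q$, at least $Q^{7/8-\eps}$ primitive
characters of $F$ of order exactly $r$, with conductors of norm at most $Q$,
have an $L$-series different from zero at $s=\frac12$, q.~e.~d.

\end{document}
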